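# Levinson's theorem for the quantum N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a topological Levinson theorem for any number N of particles in ℝ^d, d ≥ 3, with interactions decaying like |x|^{-2-ε}. Subsystems may have bound states, so rearrangement, break-up and embedded thresholds are all allowed. The only spectral hypothesis is the absence of resonances and eigenvalues at thresholds. After the scattering matrices of the subsystems are divided out, the multichannel scattering matrix becomes a norm-continuous loop of unitaries of the form 1 + compact. Its winding number is minus the number of N-body bound states, embedded ones included.

## 1. Introduction

### 1.1 Previous results

Levinson's theorem [Le] recovers the number of bound states from the scattering matrix. Kellendonk and Richard recognised it as an index theorem for the wave operator [KR, Ri]. For two particles this theory is now available in all dimensions [AR, ACLR].

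Austen, Parra, Rennie and Richard [APRR] extended it to systems with embedded thresholds, for finite-rank perturbations of a quasi-one-dimensional lattice operator; see also [NPR]. They name the N-body problem as a prospective application.

For three particles, the stationary theory is classical under the decay assumed here [GM]. Newton [Ne] factored the two-body scattering matrices out of the three-body one, and Buslaev and Merkur'ev [BM] obtained a trace formula. The physics literature contains Levinson-type relations for three bodies [Wr] and for single-channel scattering on a composite target [RS].

For N ≥ 4, integral equations have been used for weak potentials [IO], for four particles [Ha], and under analyticity assumptions [Si]. For general short-range potentials, Skibsted [Sk] proved that the scattering matrix is strongly continuous away from thresholds and eigenvalues. Two-cluster thresholds are analysed in [SW].

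To my knowledge, no index theorem of Levinson type was known for N ≥ 3, and no formula counting all bound states from the scattering matrix had been proved for general N. The main obstacle is that S(λ) − 1 is not compact and does not tend to zero as λ → ∞.

### 1.2 Setting

Fix N ≥ 2, d ≥ 3 and finite masses m_j > 0, and put 𝒩 = {1,…,N}. The particles are distinguishable. For nonempty D ⊂ 𝒩 let

$$X^D=\Big\{x\in(\mathbb R^d)^D:\ \sum m_jx_j=0\Big\},\qquad |x|^2=\sum 2m_j|x_j|^2 .$$

The letter C always denotes a set of at least two particles. For C ⊂ D we have X^C ⊂ X^D, and we write x = x^C + x_C with x^C ∈ X^C and x_C ⊥ X^C. The momentum p is decomposed in the same way. Set

$$H^D=-\Delta+\sum_{C\subset D}v_C(x^C)\ \text{ on }L^2(X^D),\qquad |v_C(y)|\lesssim\langle y\rangle^{-\rho},\quad\rho>2,$$

with real measurable v_C. Pair forces are the case v_C = 0 for |C| > 2. We drop the superscript D when D = 𝒩.

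Let E_D be the closed span of the eigenvectors of H^D. For a single particle, H^D = 0 and E_D = ℂ. A *threshold* of H^D is a sum ∑_{A∈α} e_A, where α is a partition of D into at least two clusters and e_A is an eigenvalue of H^A.

**Definition.** The system is *regular* if for every D and every threshold τ of H^D there is an r such that

$$\sup_{0<\varepsilon<1}\|\langle x\rangle^{-r}(H^D-\tau-i\varepsilon)^{-1}\langle x\rangle^{-r}\|<\infty .\tag{R}$$

For N = 2 this is the usual exclusion of a zero-energy eigenvalue or resonance. We shall prove that (R) makes every E_D finite-dimensional.

For a partition α of D, let X^D_α consist of those x ∈ X^D that are constant on each cluster of α. The *channel space* and its Hamiltonian are

$$\mathcal F^D=\bigoplus_\alpha L^2(X_\alpha^D)\otimes\bigotimes_{A\in\alpha}E_A,\qquad H_0^D=\bigoplus_\alpha\Big(-\Delta+\sum_{A\in\alpha}H^A|_{E_A}\Big).$$

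We call the summands *sectors*. The sector of singletons is L²(X^D), the *physical sector*. The one-cluster sector is E_D, and its orthogonal complement is denoted $\mathcal F^D_\circ$.

Let ι: ℱ^D → L²(X^D) send a tensor to the product of its factors. Put

$$W_\pm^D=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH^D}\iota\, e^{-itH_0^D},\qquad S^D=(W_+^D)^*W_-^D .$$

**Subsystems.** Let a be a partition of 𝒩. Write C ≤ a if C lies in a block of a, and write ⊤ for the one-block partition. In each sector, call the clusters that lie in no block of a *spectators*. The sum of the sectors with a given family Σ of spectators has the form

$$\mathcal F'\otimes\bigotimes_{A\in a}\mathcal F^{A\setminus\cup\Sigma}.\tag{1}$$

Here ℱ′ carries the centres of mass and the internal states of the spectators, and factors indexed by the empty set are omitted.

Given operators U^D on the spaces ℱ^D, let U_a act on (1) as 1 ⊗ ⨂ U^{A∖∪Σ}. In particular, S_a describes independent scattering inside the blocks of a, and S_⊤ = S. Every S_a is the identity on E_𝒩.

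**Scattering matrices.** Choosing eigenbases of the E_A splits $\mathcal F_\circ$ into channels L²(X_α), each with a threshold τ. Let 𝔥 be the direct sum, over all channels, of the L² spaces of the unit spheres of the X_α. In a channel of dimension ν put

$$(\gamma(\lambda)u)(\omega)=2^{-1/2}\kappa^{(\nu-2)/2}\,\hat u(\kappa\omega),\qquad\kappa=(\lambda-\tau)_+^{1/2}.$$

This embeds $\mathcal F_\circ$ in L²(ℝ;𝔥) and turns H_0 into multiplication by λ. We extend isometries of $\mathcal F_\circ$ by the identity. Then S_a is multiplication by unitaries S_a(λ) on 𝔥, equal to 1 on closed channels.

**Tuples.** We work with tuples T = (T_a) indexed by the partitions of 𝒩, with entrywise operations. Define commuting idempotent homomorphisms by (π_bT)_a = T_{a∧b}, where a∧b is the common refinement. Call T *connected* if T_a = 0 for all a ≠ ⊤.

Let b_1,…,b_M be the two-block partitions, in any order. Then

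$$\mathbf c=(1-\pi_{b_1})\cdots(1-\pi_{b_M})$$

is a bounded linear projection onto the connected tuples. Its multiplicative analogue defines the **reduced scattering matrix**:

$$S^{(0)}=(S_a)_a,\qquad S^{(k)}=(\pi_{b_k}S^{(k-1)})^*S^{(k-1)},\qquad S^{\rm red}=S^{(M)}_\top .\tag{2}$$

By induction π_{b_j}S^{(k)} = 1 for j ≤ k, so S^{(M)} − 1 is connected. For N = 2 we get S^red = S. For N = 3 we get Newton's operator $S_{23|1}^*S_{13|2}^*S_{12|3}^*S$.

### 1.3 Results

Write 𝕂 for the compact operators. A norm-continuous loop U of unitaries in 1 + 𝕂 has a winding number wind U ∈ ℤ. It is the net number of eigenvalues crossing −1 counterclockwise. For matrices it is the winding number of det U.

**Theorem 1 (N-body Levinson theorem).** *Let the system be regular.*

*(a) Every E_D is finite-dimensional.*

*(b) Each S_a(λ) is strongly continuous on all of ℝ, and S^red − 1 ∈ C_0(ℝ;𝕂).*

*(c) The number of bound states of H, counted with multiplicity and including embedded ones, is*

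$$\boxed{\ \dim E_{\mathcal N}=-\operatorname{wind}S^{\rm red}.\ }$$

Behind this is a formula for the wave operators. Relate time and energy by f̂(λ) = (2π)^{-1/2}∫e^{iλt}f(t)dt. Let P be the Hardy projection that multiplies f(t) by 1_{t<0}.

**Theorem 2.** *For a regular system there are explicit unitaries Θ_a on ℱ, built from the bound states, such that the tuples Ω = (Θ_a^\*W_{−,a}) and S^{(0)} satisfy*

$$(\mathbf c\,\Omega)_\top=(\mathbf cS^{(0)})_\top\,P+\text{compact},\qquad(\mathbf cS^{(0)})_\top\in C_0(\mathbb R;\mathbb K).$$

For N = 2 this reads W_− = 1 + (S − 1)P + compact, a formula of the type found in [KR].

Regularity is generic in the following sense.

**Theorem 3.** *Suppose (R) holds for all D ≠ 𝒩. Then it holds for H + g⟨x⟩^{-ρ} for all real g outside a discrete set. By induction on |D|, every system therefore becomes regular after adding arbitrarily small multiples of ⟨x^C⟩^{-ρ} to the v_C.*

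The proof has three steps.

1. We turn bound clusters into elementary particles (§3). This is in the spirit of Weinberg's quasiparticles [We], but here the redundant states are made to decay.
2. We show that connected graphs are compact and norm-continuous on the whole real axis (§4). This gives resolvent bounds through all thresholds (§5).
3. We extract the connected part of an index class (§§6–7). Grading algebras by partitions is an idea taken from [ABG].

### 1.4 Quoted results

Besides basic K-theory, Toeplitz theory and estimates for the free evolution, we use three standard facts. They hold for our potentials without (R).

**(F1)** The operators W^D_± exist and are unitary from ℱ^D onto L²(X^D). This is asymptotic completeness [SS; DG, Ch. 6].

**(F2)** Non-threshold eigenvalues have finite multiplicity, and their finite accumulation points are thresholds. The corresponding eigenfunctions decay exponentially in L² [PSS; FH; DG, Ch. 6].

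**(F3)** Let λ not be a threshold, and let f, f′ ∈ Dom⟨x⟩ be orthogonal to ker(H − λ). Then ⟨f,(H − λ − iε)^{-1}f′⟩ is bounded as ε ↓ 0 [PSS; ABG, Ch. 9]. If λ is an eigenvalue, this is Mourre's theorem applied to H plus the eigenprojection at λ, as in [AHS].

## 2. Cluster operators

In §§2–4 we assume that the E_D are finite-dimensional and contain no threshold eigenvectors. Everything there except Lemma 6 remains valid if E_𝒩 is replaced by {0}. This option is used in the induction of §5.

Functions of x and of p act on each sector by restriction to X_α. The sectors in which C is a union of clusters add up to a tensor product ℱ^C ⊗ ℱ″. On it H_0 is a tensor sum, and x_C and p_C act on the second factor.

A bounded operator Y on ℱ^C defines a **C-operator**, equal to Y ⊗ 1 on these sectors and to 0 on all others. We denote it by Y as well, on any ℱ^D with D ⊃ C. It changes only the clusters inside C. Hence:

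- A C-operator Y commutes with functions of x_C and of p_C, and Y(t) = e^{itH_0}Ye^{-itH_0} is again a C-operator.
- A C-operator and a C′-operator commute if C ∩ C′ = ∅.
- Their product is always a (C ∪ C′)-operator. Indeed, it vanishes unless both sets are unions of clusters in the intermediate sector.

Call Y *locally compact* if it is compact on ℱ^C. Call it *r-decaying* if ⟨x^C⟩^rY and ⟨x^C⟩^rY^\* are bounded.

A family C_1,…,C_n is *connected* if ⊤ is the only partition a with all C_l ≤ a. Let [C_1,…,C_n] be the scalar tuple whose a-entry is 1 if all C_l ≤ a, and 0 otherwise. Each π_b either fixes or kills this tuple. Consequently

$$\mathbf c1=0,\qquad\mathbf c[C_1,\dots,C_n]=\begin{cases}[C_1,\dots,C_n]&\text{if the family is connected,}\\0&\text{otherwise.}\end{cases}\tag{3}$$

**Lemma 4.** *(i) An r-decaying C-operator is bounded on Dom⟨x⟩^r. If C ∩ C′ ≠ ∅, the product of an r-decaying C-operator Y and an r-decaying C′-operator Z is r-decaying.*

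*(ii) A product of locally compact operators over a connected family, in any order, is compact on ℱ.*

*Proof.* (i) The first claim follows from ⟨x⟩^r ≲ ⟨x^C⟩^r + ⟨x_C⟩^r.

For the second, work on ℱ^{C∪C′}. Since X^C + X^{C′} = X^{C∪C′}, we have ⟨x_C⟩^r = μ(x)(⟨x^C⟩^r + ⟨x^{C′}⟩^r) with μ bounded. So

$$\langle x_C\rangle^rYZ=Y\langle x^C\rangle^r\mu Z+Y\mu\langle x^{C'}\rangle^rZ$$

is bounded. So is ⟨x^C⟩^rYZ, and hence so is ⟨x⟩^rYZ. The adjoint is treated in the same way.

(ii) First take two overlapping factors. By approximation they may be assumed to have finite rank and Schwartz kernels. By (i) and its analogue for p, their product maps ℱ^{C∪C′} boundedly into Dom⟨x⟩ ∩ Dom⟨p⟩. It is therefore locally compact.

In general, choose overlapping C_i, C_j with j − i > 0 minimal. The sets between them are disjoint from both, so these two factors can be brought together and merged. Induct on n. ∎

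## 3. Dressing

Let Q_C be the C-operator given by the projection onto E_C. It projects onto the sectors that have C as a cluster. Regard v_C as a C-operator acting only in the physical sector of ℱ^C. Define

$$\tilde H^D=H_0^D+\sum_{C\subset D}(v_C-iQ_C).$$

This operator preserves sectors and equals H^D on the physical one. On a sector with k composite clusters it is a self-adjoint operator minus ik. So it is normal, and $e^{-it\tilde H^D}$ is a contraction for t ≥ 0.

Fix a linear order on the sets C in which smaller sets come first. Products below are taken in this order from left to right. Define finite-rank operators θ_D on ℱ^D recursively by

$$j_D=\Big(\prod_{C\subsetneq D}(1+\theta_C)\Big)^*\iota\,Q_D,\qquad\theta_D=-(j_D-Q_D)(j_D-Q_D)^*,\qquad\Theta^D=\prod_{C\subset D}(1+\theta_C).$$

The map j_D sends E_D isometrically into $\mathcal F^D_\circ$. Thus 1 + θ_D is the self-adjoint unitary that exchanges ψ ∈ E_D with j_Dψ. In particular,

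$$\Theta^D\psi=\iota\psi\qquad(\psi\in E_D).\tag{4}$$

Put $K^D=(\Theta^D)^*\tilde H^D\Theta^D$. Define $\tilde H_a$, Θ_a and K_a on ℱ by the same formulas, using only the sets C ≤ a. On (1), K_a is the tensor sum of the K^{A∖∪Σ} and a free Hamiltonian on ℱ′.

Let G_C be the C-operator equal to ⟨x^C⟩^{-ρ/2} on $\mathcal F^C_\circ$ and to **zero on E_C**.

**Lemma 5.** *There are bounded C-operators J_C, acting in $\mathcal F^C_\circ$ and independent of a and D, such that*

$$K_a=H_0+\sum_{C\le a}G_CJ_CG_C,\qquad K^D=H_0^D+\sum_{C\subset D}G_CJ_CG_C .$$

*Proof.* We first show by induction that θ_D and [H_0,θ_D] are r-decaying for every r. Let 𝒟 be the space of u ∈ Dom H_0^D such that u and H_0^Du lie in every Dom⟨x⟩^r. It contains ιE_D by (F2). It is invariant under θ_C for C ⊊ D, by Lemma 4(i) and the induction hypothesis. So j_D has range in 𝒟, which proves the claim.

Now perform the conjugations one at a time. Suppose the current operator is H_0 + ∑_{C≤a}Y_C, with ρ-decaying C-operators Y_C independent of a. This is true at the start. Conjugation by 1 + θ, where θ = θ_{C′} and C′ ≤ a, has three effects:

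- It adds the C′-operator (1 + θ)[H_0,θ].
- It leaves Y_C unchanged if C ∩ C′ = ∅.
- It adds θY_C + Y_Cθ + θY_Cθ if C ∩ C′ ≠ ∅.

The last term is a ρ-decaying (C ∪ C′)-operator. It is present exactly when C ≤ a and C′ ≤ a, that is, when C ∪ C′ ≤ a. So the form of the operator persists. We obtain K_a = H_0 + ∑_{C≤a}V_C with V_C ρ-decaying, and likewise for K^D.

By (4), E_D reduces K^D, and K^D = H_0^D there. For C ⊊ D, both V_C and V_C^\* vanish on E_D. Hence V_D and V_D^\* vanish on E_D too. Finally, J_D = ⟨x^D⟩^{ρ/2}V_D⟨x^D⟩^{ρ/2} is bounded by interpolation. ∎

**Lemma 6.** *Regard W_−^D as a map into the physical sector. Let Ω_a = Θ_a^\*W_{−,a} and F_a = ∏_{C≤a}(1 − Q_C). Then*

$$\Omega_a=\operatorname*{s-lim}_{t\to+\infty}e^{-itK_a}e^{itH_0},\qquad S_a=\operatorname*{w-lim}_{t\to+\infty}e^{itH_0}e^{-2itK_a}e^{itH_0},\tag{5}$$

$$\Omega_a^*\Omega_a=1,\qquad\Omega_a\Omega_a^*=\Theta_a^*F_a\Theta_a .\tag{6}$$

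*Proof.* Equation (6) follows from (F1) and (1). By (1), it suffices to prove (5) for a = ⊤ and an arbitrary system.

We claim that (Θ − ι)e^{-itH_0} → 0 strongly as t → ±∞. Consider states e^{itΔ}φ ⊗ ξ with φ ∈ L²(X_α) and ξ ∈ ⨂_{A∈α}ℱ^A. If C ≤ α, then θ_C acts only on ξ. Otherwise x^C does not vanish identically on X_α. Then ⟨x^C⟩^{-1}, and hence θ_C, applied to the state tends to zero.

So on the sector α we may asymptotically replace Θ by 1 ⊗ ⨂_{A∈α}Θ^A. By (4) this operator equals ι there, which proves the claim.

Since $\tilde H=H$ on the physical sector, it follows that e^{-itK}e^{itH_0} → Θ^\*W_− and (e^{-itK})^\*e^{-itH_0} → Θ^\*W_+ strongly as t → +∞. This gives (5). ∎

The sector E_𝒩 reduces every K_a, and Ω_a is the identity there. In §§4–6 we work on $\mathcal F_\circ$.

## 4. Connected graphs on the real axis

The first lemma is a version of the estimates of Iorio and O'Carroll [IO].

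**Lemma 7.** *There is a δ > 0 such that:*

*(a) ‖G_Ce^{-itH_0}G_{C′}‖ ≲ ⟨t⟩^{-1-δ} if C ∩ C′ ≠ ∅.*

*(b) ∫‖G_Ce^{-itH_0}u‖²dt ≲ ‖u‖².*

*(c) For all C and C′, the integral ∫q(t)G_Ce^{-itH_0}G_{C′}dt converges strongly and is bounded, both uniformly over measurable q with |q| ≤ 1.*

*(d) The operator Z_C = G_C1(|p^C| ≤ R) is locally compact, and ∫‖(G_C − Z_C)e^{-itH_0}u‖²dt ≲ R^{-1}‖u‖².*

*Proof.* (a) All factors preserve sectors. In a sector where both weights are nonzero, C and C′ share a cluster A. They also contain clusters A′ ≠ A and A″ ≠ A respectively.

Let y and y′ be the positions of A relative to A′ and A″. Then G_C ≲ ⟨y⟩^{-ρ/2} and G_{C′} ≲ ⟨y′⟩^{-ρ/2}. With m_A the mass of the cluster A,

$$[y_k(t),y'_l]=-it\beta\,\delta_{kl},\qquad\beta=m_A^{-1}+\delta_{A'A''}m_{A'}^{-1}>0 .$$

By the Stone–von Neumann theorem, for t ≠ 0 the pair (y′, y(t)) is unitarily equivalent to a multiple of (x, tβp) on L²(ℝ^d). Use ‖f(tβp)f(x)‖ ≲ |t|^{-d/q}‖f‖²_q with f = ⟨·⟩^{-ρ/2} and max(2, 2d/ρ) < q < d.

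(b) This follows from (a) with C = C′, by the TT^\* argument and Young's inequality.

(c) For overlapping sets use (a). For disjoint sets the weights act on different tensor factors, so

$$|\langle u',G_Ce^{-itH_0}G_{C'}u\rangle|\le\|G_{C'}e^{itH_0}u'\|\,\|G_Ce^{-itH_0}u\|.$$

Apply Cauchy–Schwarz and (b).

(d) Local compactness is clear. For the bound, apply in each sector of $\mathcal F^C_\circ$ the smoothing estimate ∫‖⟨x⟩^{-1}⟨p⟩^{1/2}e^{itΔ}u‖²dt ≲ ‖u‖². It holds in dimension at least 3 [KY]. ∎

For z = λ + iε in the closed upper half-plane $\overline{\mathbb C}_+$, put

$$B^\pm_{CC'}(z)=\pm i\int_{\pm t>0}e^{i\lambda t-\varepsilon|t|}\,G_Ce^{-itH_0}G_{C'}\,dt .\tag{7}$$

For ε > 0 this is G_C(H_0 − λ ∓ iε)^{-1}G_{C′}. By Lemma 7(c), these functions are bounded and \*-strongly continuous on $\overline{\mathbb C}_+$. Multiplication by such functions preserves C_0(·;𝕂).

A **graph** is a function

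$$\mathcal G(z)=Y_1B^\pm_{C_1C_2}(z)\,Y_2\cdots B^\pm_{C_{n-1}C_n}(z)\,Y_n,$$

where Y_l is any bounded C_l-operator and the signs are arbitrary. Restricted to real z, it is a multiplication operator on $L^2(\mathbb R;\mathcal F_\circ)$. A **marked graph** 𝒢^♯ is obtained from this operator by replacing at least one Y_l by PY_l.

**Proposition 8.** *If n ≥ 2 and C_1,…,C_n is connected, then $\mathcal G\in C_0(\overline{\mathbb C}_+;\mathbb K)$, and 𝒢^♯ − P𝒢 is compact.*

The difficulty is that consecutive sets may all be disjoint, as in 12, 34, 15, 23. Lemma 7(a) then applies to no factor.

*Proof.* Write 1_{t>0} = ∑_{k∈ℤ}χ(2^{-k}t) with 0 ≤ χ ∈ C_c^∞(1/2,2). Inserting this in each factor (7) gives pieces 𝒢_k and 𝒢^♯_k, indexed by k ∈ ℤ^{n−1}.

Fix ε ≥ 0 and regard the pieces as operators on $L^2(\mathbb R;\mathcal F_\circ)$. All constants below are independent of ε. By Lemma 7(c) and the trivial bound on short time intervals, each piece has norm

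$$\lesssim\prod_l\min(1,2^{k_l}).\tag{8}$$

We shall show that it also has norm

$$\lesssim L^{-\delta},\qquad L=2^{\max_lk_l}.\tag{9}$$

*Step 1: time representation.* Put U_1 = G_{C_1}, U_n = G_{C_n}, and U_l = G_{C_l}Y_lG_{C_l} for 1 < l < n. Take functions f, h with compact support in time. Up to a phase, the matrix element of a piece between them is

$$\int\phi(s)\prod_{l\text{ marked}}1_{s_l<0}\ \big\langle\tilde f(s_1),\,U_1(s_1)\cdots U_n(s_n)\,\tilde h(s_n)\big\rangle\,ds .\tag{10}$$

Here f̃(s) = e^{isH_0}Y_1^\*f(s), h̃(s) = e^{isH_0}Y_nh(s), and

$$\phi(s)=\prod_l\chi\big(\pm2^{-k_l}(s_l-s_{l+1})\big)e^{-\varepsilon|s_l-s_{l+1}|}.$$

The function φ is the Fourier transform of a measure whose total variation is bounded independently of k and ε. The integrand is supported in a bounded cube. We restrict all integrals to that cube, which justifies the uses of Fubini's theorem below.

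*Step 2: links.* A *chain* is an increasing sequence of indices in which consecutive sets overlap. Call i < j a *link* if (i,j) is the only chain from i to j.

If C_i and C_j overlap, the steps of a longest chain from i to j are links. So the links connect {1,…,n}.

Given a link (i,j), let I be the set of indices strictly between i and j that can be reached from i by a chain. Let I′ be the set of the other indices between them. Reorder the factors in (10) as

$$1,\dots,i-1,\quad I',\quad i,\ j,\quad I,\quad j+1,\dots,n .\tag{11}$$

This exchanges only disjoint sets. Indeed, an index in I′ overlaps neither i nor an earlier index in I, and an index in I does not overlap j. So the product is unchanged.

*Step 3: some link is long.* Choose η ∈ C_c^∞(−1,1) equal to 1 on [−1/2,1/2]. For a link e = (i,j) put η_e(s) = η(2n(s_i − s_j)/L).

If all η_e(s) are nonzero, any two of the times differ by less than L/2, and so φ(s) = 0. Ordering the links, we get

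$$\phi=\sum_e(1-\eta_e)\,\phi\prod_{e'<e}\eta_{e'} .$$

Each φ∏_{e′<e}η_{e′} is the Fourier transform of a measure of uniformly bounded variation. It therefore suffices to bound (10) with its scalar factor replaced by (1 − η_e)∏_l q_l(s_l), where |q_l| ≤ 1.

Use the order (11) and integrate over all variables except s_i and s_j. By Lemma 7(b), an interior variable gives an operator ∫q_l(s)U_l(s)ds of norm ≲ 1. An end variable gives a vector of norm ≲ ‖f‖ or ≲ ‖h‖. What remains is bounded by a constant times

$$\iint_{|s-s'|\ge L/4n}\|u(s)\|\,\|G_{C_i}(s)G_{C_j}(s')\|\,\|u'(s')\|\,ds\,ds',$$

where ‖u‖_{L²} ≲ ‖f‖ and ‖u′‖_{L²} ≲ ‖h‖. To see the bound on u, note that if i = 1, then u(s) is a fixed bounded operator applied to f̃(s). If i > 1, it is G_{C_i}(s) applied to a fixed vector, and Lemma 7(b) applies. The case of u′ is symmetric.

Lemma 7(a) and Young's inequality now give (9).

*Step 4: compactness.* Combining (8) and (9) bounds the pieces by a constant times ∏2^{-δ′|k_l|}, for some δ′ > 0. So their sums converge in norm, uniformly in ε. By Lemma 7(c) the sums are 𝒢 and 𝒢^♯. It remains to treat a fixed k.

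In each truncated factor (7), replace G_C by Z_C and G_{C′} by Z_{C′}^\*. Expand the time cutoff as a Fourier integral, as above. Lemma 7(b,d) then shows that the error is O(R^{-1/2}) in norm, uniformly in ε.

After this replacement, 𝒢_k(z) has the form ∫e^{iλ∑t_l}φ_ε(t)κ(t)dt. Here φ_ε has compact support away from the hyperplanes t_l = 0, and

$$\kappa(t)=Y_1Z_{C_1}e^{-it_1H_0}Z_{C_2}^*Y_2Z_{C_2}\cdots e^{-it_{n-1}H_0}Z_{C_n}^*Y_n .$$

Move the propagators to the right. By Lemma 4(ii), κ(t) is compact. It is also norm-continuous, because t ↦ Y(t) is norm-continuous for locally compact Y. The Riemann–Lebesgue lemma gives membership in $C_0(\overline{\mathbb C}_+;\mathbb K)$.

Finally, the time representation of 𝒢^♯_k − P𝒢_k contains the factor ∏_{marked}1_{s_l<0} − 1_{s_1<0}. This vanishes when all s_l have the same sign, so it confines all times to a bounded interval. Approximate κ uniformly by finite sums of scalar functions times finite-rank operators. This exhibits the difference as a norm limit of Hilbert–Schmidt operators. ∎

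## 5. Resolvent bounds through all thresholds

Let G be the column (G_C)_C, and let J = ⨁J_C. Let G_a and J_a retain only the components with C ≤ a. Put

$$\mathcal R_a(z)=G_a(K_a-z)^{-1}G_a^*,\qquad B_a(z)=G_a(H_0-z)^{-1}G_a^*,\qquad\Lambda_a=1+JB_a .$$

For Im z > 0 the resolvent identity gives

$$\Lambda_a^{-1}=1-J\mathcal R_a,\qquad\mathcal R_a=B_a\Lambda_a^{-1}.\tag{12}$$

The function Λ_a extends \*-strongly continuously to $\overline{\mathbb C}_+$. So if Λ_a(λ + iε)^{-1} is bounded as ε ↓ 0, then Λ_a(λ) and its adjoint are bounded below. In that case Λ_a(λ) is invertible, with the same bound.

Let 𝔅 be the closed span of 1 and the tuples [C_1,…,C_n]𝒢 with n ≥ 2, where 𝒢 is placed in the matrix entry (C_1,C_n). It is a C\*-algebra of tuples of bounded \*-strongly continuous functions on $\overline{\mathbb C}_+$, and it contains Λ = (Λ_a). By (3) and Proposition 8,

$$T\in\mathfrak B\text{ connected}\quad\Longrightarrow\quad T_\top\in C_0(\overline{\mathbb C}_+;\mathbb K).\tag{13}$$

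**Proposition 9.** *For a regular system, dim E_𝒩 < ∞ and sup_{Im z>0}‖ℛ_a(z)‖ < ∞ for every a. Hence Λ is invertible in 𝔅.*

*Proof.* Induct on N. We may assume the statement for all proper subsystems; by (R) they have no threshold eigenvectors. Steps 1–3 do not use (R) for D = 𝒩. They apply whether the dressing uses {0} or a finite-dimensional E_𝒩, and they allow Im v_𝒩 ≤ 0.

*Step 1: a ≠ ⊤.* For a proper subsystem D, the resolvent identity gives

$$G(K^D-z)^{-1}=\big(1-G(K^D-z)^{-1}G^*J\big)\,G(H_0^D-z)^{-1},$$

where G and J now refer to that subsystem. There is a similar identity for the adjoint. The induction hypothesis, Plancherel's theorem and Lemma 7(b) give

$$\int_0^\infty\Big(\|G_Ce^{-itK^D}u\|^2+\|G_C(e^{-itK^D})^*u\|^2\Big)dt\lesssim\|u\|^2\qquad(C\subset D).\tag{14}$$

Consider G_C(K_a − z)^{-1}G_{C′} on a summand (1). If both weights act on the same factor ℱ^D, diagonalise the remaining part of K_a. That part is normal, with spectrum in the closed lower half-plane, so the induction hypothesis gives a uniform bound.

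If the weights act on different factors ℱ^D and ℱ^{D′}, then for t ≥ 0

$$|\langle u',G_Ce^{-itK_a}G_{C'}u\rangle|\le\|G_{C'}(e^{-itK^{D'}})^*u'\|\,\|G_Ce^{-itK^D}u\|,$$

and (14) gives the bound. Thus Λ_a is uniformly invertible on $\overline{\mathbb C}_+$ for a ≠ ⊤.

*Step 2: a parametrix.* Discard the ⊤-entry of all tuples. By Step 1 and spectral permanence, the image of Λ is invertible in the image of 𝔅. Lift its inverse to 𝔅, and let Ξ be the ⊤-entry of the lift. By (13),

$$\Xi\Lambda_\top=1-L_1,\qquad\Lambda_\top\Xi=1-L_2,\qquad L_1,L_2\in C_0(\overline{\mathbb C}_+;\mathbb K).$$

In particular Λ_⊤^{-1} is bounded for large |z|. Also Λ_⊤^{-1} = Ξ + L_1Ξ + L_1Λ_⊤^{-1}L_2. So by (12),

$$\mathcal R_\top=O(1)-B_\top L_1J\,\mathcal R_\top L_2 .\tag{15}$$

*Step 3: weak bounds suffice.* Let λ ∈ ℝ. We prove two claims.

(i) *If ⟨f,(K − λ − iε)^{-1}f′⟩ is bounded as ε ↓ 0 for all compactly supported f, f′, then Λ_⊤(λ) is invertible.*

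Suppose ‖ℛ_⊤(λ + iε_k)‖ → ∞ for some ε_k ↓ 0. The normalised operators ℛ_⊤/‖ℛ_⊤‖ then tend weakly to 0. In (15) they are multiplied on both sides by norm-convergent compact operators, so they tend to 0 in norm. This is a contradiction. Hence ℛ_⊤(λ + iε) is bounded, and (12) gives the claim.

(ii) *If Λ_⊤(λ) is invertible, then ℛ_⊤(z) is bounded for z near λ with Im z > 0.*

Otherwise there are z_k → λ and unit vectors u_k with Λ_⊤(z_k)u_k → 0. Then u_k − L_1(z_k)u_k → 0. So a subsequence converges to a unit vector in ker Λ_⊤(λ), a contradiction.

To check the hypothesis of (i), let F = F_⊤ be the projection onto the physical sector. On the other sectors Im $\tilde H$ ≤ −1. Hence

$$\langle f,(K-z)^{-1}f'\rangle=\langle F\Theta f,(H-z)^{-1}F\Theta f'\rangle+O(1).\tag{16}$$

By Lemma 4(i), FΘf and FΘf′ lie in every Dom⟨x⟩^r.

*Step 4: conclusion.* First perform the dressing with {0} in place of E_𝒩. By (R), (16) and Steps 2–3, ℛ_⊤ is bounded near each of the finitely many thresholds and for large |z|.

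Since G_𝒩 is injective and K is normal, an eigenvalue of H would make G_𝒩(K − z)^{-1}G_𝒩 unbounded near it. So H has no eigenvalues in these regions. By (F2), dim E_𝒩 < ∞.

Now perform the dressing with E_𝒩. For $f\in\mathcal F_\circ$, equation (4) shows that FΘf is orthogonal to all eigenvectors of H. So (16) is bounded along z = λ + iε for every real λ: by (R) at thresholds, and by (F3) elsewhere.

Steps 2–3 and compactness give the uniform bound on ℛ_⊤. By (12) and spectral permanence, Λ^{-1} ∈ 𝔅. ∎

This proves Theorem 1(a).

*Proof of Theorem 3.* Dress with {0} in place of E_𝒩, and let w = ⟨x⟩^{-ρ}. Replacing H by H + gw changes only J_𝒩, and changes it affinely in g. The thresholds do not change.

For g = −i, taking imaginary parts gives ‖w^{1/2}(H − iw − z)^{-1}w^{1/2}‖ ≤ 1 for Im z > 0. By (16) and Step 3(i), Λ_⊤(τ;−i) is invertible at every threshold τ.

By Proposition 8, Λ_⊤(τ;g) − Λ_⊤(τ;−i) is g + i times a fixed compact operator. So Λ_⊤(τ;g) is invertible for g outside a discrete set. For such real g, Step 3(ii) bounds G_𝒩(K − z)^{-1}G_𝒩 near τ. Since Θ and Θ^\* preserve the weighted spaces, (R) follows with r = ρ/2. ∎

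## 6. The wave operators

From now on the system is regular. Put Γ_C(λ) = γ(λ)G_C, and let Γ be the row (Γ_C)_C. Stone's formula gives

$$2\pi i\,\Gamma_C^*\Gamma_{C'}=B^+_{CC'}-B^-_{CC'}\quad\text{on }\mathbb R.\tag{17}$$

**Lemma 10.** *Each Γ_C is bounded and \*-strongly continuous on ℝ, and Γ_𝒩 ∈ C_0(ℝ;𝕂).*

*Proof.* For smooth compactly supported u, the function Γ_C(λ)u is continuous, because every channel has dimension ν ≥ 3. So (17) holds on such vectors at every λ. This gives boundedness and strong continuity.

For the adjoint, take a smooth function φ on the sphere of a channel in which G_C ≠ 0. Put w(y) = ∫e^{iy·ω}φ(ω)dω, which is O(⟨y⟩^{-(ν−1)/2}). For κ > 0,

$$\|\Gamma_C(\lambda)^*\varphi\|^2=\text{const}\int_{X_\alpha}\kappa^{-2}\langle y^C/\kappa\rangle^{-\rho}|w(y)|^2\,dy .$$

The integrand is at most |y^C|^{-2}|w(y)|². This is integrable, because y ↦ y^C has rank at least 3. Since ρ > 2, the integrand also tends to 0 almost everywhere as κ → 0.

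So ‖Γ_C(λ)^\*φ‖ is continuous on ℝ. Together with weak continuity, this gives strong continuity of Γ_C^\*.

Finally, Γ_𝒩^\*Γ_𝒩 ∈ C_0(ℝ;𝕂) by (17) and Proposition 8. Multiplying by an approximate unit of this algebra shows that Γ_𝒩 ∈ C_0(ℝ;𝕂). ∎

Let T_a = Λ_a^{-1}J_a, which equals J_a − J_aℛ_aJ_a for Im z > 0. Let (Φu)(t) = Ge^{-itH_0}u. Then Φ is bounded by Lemma 7(b), and the Fourier transform of Φu is (2π)^{1/2}Γ^\*u.

Applying Duhamel's formula twice gives, for t′ < t,

$$e^{itH_0}e^{-i(t-t')K_a}e^{-it'H_0}=1-i\,\Phi^*1_{[t',t]}\,T_a\,1_{[t',t]}\Phi .$$

Here T_a acts as the Fourier multiplier T_a(λ). To identify the convolution in Duhamel's formula with this multiplier, damp its kernel by e^{-εs} and let ε ↓ 0, using Proposition 9. By (5),

$$\Omega_a=1-2\pi i\,\Gamma PT_aP\Gamma^*,\qquad S_a(\lambda)=1-2\pi i\,\Gamma(\lambda)T_a(\lambda)\Gamma(\lambda)^* .\tag{18}$$

In particular, each S_a(λ) is \*-strongly continuous on ℝ.

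Let 𝒯 be the closed span of 1 and the tuples

$$[C_1,\dots,C_n]\ \Gamma_{C_1}\mathcal G^\sharp\,\Gamma_{C_n}^*,\qquad n\ge1,\tag{19}$$

acting on L²(ℝ;𝔥). By (17), 𝒯 is a C\*-algebra, and it is invariant under all π_b. Since Λ^{-1} ∈ 𝔅, equation (18) shows that Ω ∈ 𝒯.

As t → +∞, e^{itλ}Pe^{-itλ} tends strongly to 1. So the entrywise \*-strong limit

$$\sigma(T)=\lim_{t\to+\infty}e^{it\lambda}\,T\,e^{-it\lambda}$$

exists for all T ∈ 𝒯. It is a \*-homomorphism that commutes with the π_b. On (19) it erases the marks, and σ(Ω) = S^{(0)}.

**Proposition 11.** *If T ∈ 𝒯 is connected, then σ(T)_⊤ ∈ C_0(ℝ;𝕂), and T_⊤ − σ(T)_⊤P is compact.*

*Proof.* We have T = **c**T. By (3) and continuity, it suffices to treat (19) for a connected family.

The function 𝒢Γ_{C_n}^\* lies in C_0(ℝ;𝕂). For n ≥ 2 this follows from Proposition 8. For n = 1 we have C_1 = 𝒩, and it follows from Lemma 10. Moreover, 𝒢^♯ − P𝒢 is compact, and it is zero for n = 1.

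The Hardy projection commutes with C_0(ℝ;𝕂) modulo compact operators. Hence, modulo compact operators,

$$\Gamma_{C_1}\mathcal G^\sharp\Gamma_{C_n}^*\equiv\Gamma_{C_1}P\,\mathcal G\,\Gamma_{C_n}^*\equiv\Gamma_{C_1}\mathcal G\,\Gamma_{C_n}^*P.\qquad∎$$

Taking T = **c**Ω proves Theorem 2.

Next, S^{(M)} − 1 is a connected element of σ(𝒯). Applying **c** to any lift gives a connected lift T^red ∈ 𝒯. By Proposition 11,

$$S^{\rm red}-1\in C_0(\mathbb R;\mathbb K),\qquad 1+T^{\rm red}_\top=1+(S^{\rm red}-1)P+\text{compact}.\tag{20}$$

This completes the proof of Theorem 1(b).

## 7. The index

When subsystems have bound states, the isometry Ω_⊤ has infinite-dimensional cokernel. We need to extract a finite integer from it.

Call a C\*-algebra 𝔄 of operator tuples *admissible* if it is invariant under all π_b and its connected elements have compact ⊤-entry. Let 𝔄^c be the ideal of connected elements. On K-groups put $\mathbf c_*=\prod_k(1-\pi_{b_k*})$.

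**Lemma 12.** *The map K_0(𝔄^c) → K_0(𝔄) is injective, and its image is the range of the idempotent $\mathbf c_*$.*

*Proof.* Put 𝔄_k = ⋂_{j≤k}ker π_{b_j}, so that 𝔄_0 = 𝔄 and 𝔄_M = 𝔄^c. The map π_{b_k} is an idempotent endomorphism of 𝔄_{k−1} with kernel 𝔄_k. By split exactness, K_0(𝔄_k) injects into K_0(𝔄_{k−1}), with image the range of $1-\pi_{b_k*}$. Iterate. ∎

For admissible 𝔄, define the **connected rank** as the composition

$$\operatorname{rk}:\ K_0(\mathfrak A)\xrightarrow{\ \mathbf c_*\ }K_0(\mathfrak A^c)\longrightarrow K_0(\mathbb K)=\mathbb Z,$$

where the second map is induced by the ⊤-entry. By Lemma 12, rk is compatible with inclusions of admissible algebras.

*Proof of Theorem 1(c).* Let e = 1 − ΩΩ^\*. This is a tuple of projections supported in $\mathcal F_\circ$. We compute its connected rank in two admissible algebras. Both contain the algebra generated by the tuples π_be, extended by zero, so the two answers agree.

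*First computation.* The ideal 𝒥 = ker σ is admissible by Proposition 11. Let ∂ be the index map of

$$0\to\mathcal J\to\mathcal T\to\sigma(\mathcal T)\to0 .$$

The isometry Ω lifts the unitary S^{(0)}, so ∂[S^{(0)}] = −[e]. By (2), $[S^{(M)}]=\mathbf c_*[S^{(0)}]$ in K_1(σ(𝒯)). Naturality of ∂ gives $\partial[S^{(M)}]=-\mathbf c_*[e]$.

The extension 0 → 𝒥^c → 𝒯^c → σ(𝒯^c) → 0 maps into the extension above. Through the ⊤-entry, it also maps into the Calkin extension. Since 1 + T^red lifts S^{(M)}, naturality gives

$$-\operatorname{rk}[e]=\operatorname{ind}(1+T^{\rm red}_\top)=\operatorname{wind}S^{\rm red}.$$

The last equality follows from (20) and the Gohberg–Krein index theorem for Toeplitz operators. To fix the sign, note that P projects onto the Hardy space of the lower half-plane. There the symbol (λ + i)/(λ − i) has index −1, and its winding number is −1.

*Second computation.* On ℱ, let 𝔏 be the closed span of the tuples [C_1,…,C_n]Y_1⋯Y_n, where each Y_l is a locally compact C_l-operator. It is admissible by (3) and Lemma 4(ii).

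The tuples q_C = [C]Q_C are commuting projections in 𝔏, and (Θ_a) is a unitary in 1 + 𝔏. By (6) and inclusion–exclusion, in K_0(𝔏) we have

$$[e]=\Big[1-\prod_C(1-q_C)\Big]=\sum_{\Sigma\ne\emptyset}(-1)^{|\Sigma|+1}\Big[\prod_{C\in\Sigma}q_C\Big].$$

A product in this sum vanishes unless the members of Σ are pairwise disjoint. Suppose they are, and that Σ ≠ {𝒩}. Choose C ∈ Σ and put b = {C, 𝒩∖C}. Then π_b fixes the product, so $\mathbf c_*$ kills its class.

Only q_𝒩 remains. It is connected, and its ⊤-entry has rank dim E_𝒩. Thus rk[e] = dim E_𝒩.

Comparing the two computations gives dim E_𝒩 = −wind S^red. ∎

## 8. Remarks on the hypotheses

**Finite masses are necessary.** Take N = 3, m_1 = ∞ and only the forces v_{12} and v_{13}. Then H = h_2 ⊗ 1 + 1 ⊗ h_3. Suppose each h_j is regular and has one bound state, so that H has exactly one bound state.

Here S^red is the identity on the three-particle channel. On each of the two other channels it is a shifted two-body scattering matrix. Its winding number is therefore −2, and the formula fails. So the absence of correction terms in Theorem 1 depends on recoil, which enters through β > 0 in Lemma 7(a).

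**Some threshold hypothesis is necessary.** Already for N = 2 and d = 3, a zero-energy resonance adds a term 1/2. For N = 3, resonant pairs can produce infinitely many bound states by the Efimov effect. Such singular cases are not treated here.

**Genericity.** The perturbations in Theorem 3 include small many-body forces. Theorems 1 and 2 apply to every regular system of pair forces, but genericity within that smaller class is not claimed.
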